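\documentclass{elsarticle}

\usepackage[colorlinks=true, urlcolor=black, citecolor=black, linkcolor=black]{hyperref}
\usepackage{amssymb}
\usepackage{amsmath}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newdefinition{dfn}[thm]{Definition}
\newdefinition{rmk}[thm]{Remark}
\newdefinition{ass}{Assumption}
\newproof{proof}{Proof}

\newcommand{\JS}{\mathcal{Z}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{id}}

\title{Weyl Groupoids of Simple Group C*-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the reduced C*-algebra of Thompson's group $V$ has a Cartan subalgebra. We also construct a torsion-free C*-simple group whose reduced C*-algebra is that of an \'etale equivalence relation, and so has a C*-diagonal. In both cases the group C*-algebra is shown to be isomorphic to a crossed product of an infinite tensor power of the Jiang-Su algebra by the same group.
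\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

A Cartan subalgebra presents a C*-algebra as an algebra of sections over an \'etale groupoid, its Weyl groupoid (see \cite{Kum86} and \cite{Ren08}). This groupoid is always effective. Bice \cite{Bic21} removed that restriction by building the groupoid from ultrafilters in a *-semigroup. His construction recovers groupoids with arbitrary isotropy, the extreme case being a group. It is then natural to ask how much of this isotropy belongs to the C*-algebra, and how much only to the chosen presentation.

The basic test case is the reduced C*-algebra $C^*_r(\Gamma)$ of a discrete group, which comes from a groupoid consisting of nothing but isotropy. When does it also come from an effective groupoid, i.e.\ when does it have a Cartan subalgebra? The systematic study of this existence problem was begun by Li and Renault \cite{LR19}. The known answers are mainly of two kinds.
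\begin{enumerate}
\item Cartan subalgebras can be obtained from suitable abelian normal subgroups (see \cite{DGNRW20}).
\item They can be ruled out by von Neumann algebraic rigidity, as for non-abelian free groups and many others (see \cite[\S4]{LR19}).
\end{enumerate}
Recall that $\Gamma$ is \emph{C*-simple} if $C^*_r(\Gamma)$ is simple. Such a group has no non-trivial amenable normal subgroup, so the first method never applies. Nor do the existence theorems for classifiable C*-algebras in \cite{Li20} and \cite{ES26}, as $C^*_r(\Gamma)$ is not nuclear unless $\Gamma$ is trivial. To our knowledge, no non-trivial C*-simple group was known to have a Cartan subalgebra in its reduced C*-algebra.

We show that such groups exist, that one of the best known finitely presented simple groups is among them, and that the isotropy can disappear completely. Writing $\JS$ for the Jiang-Su algebra, we prove the following.
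\begin{enumerate}
\item For Thompson's group $V$, acting on the dyadic points $D$ of the Cantor set,
\[C^*_r(V)\cong\JS^{\otimes D}\rtimes_rV.\]
Consequently $C^*_r(V)$ has a Cartan subalgebra. The same holds for all the Higman-Thompson groups $V_n$ (Theorem \ref{Thompson}).
\item Every countable group is a retract of a C*-simple group whose reduced C*-algebra has a Cartan subalgebra (Corollary \ref{Retracts}).
\item There is a torsion-free residually finite C*-simple group $\Gamma$ and a minimal \emph{principal} \'etale groupoid $G$ with $C^*_r(\Gamma)\cong C^*_r(G)$ (Theorem \ref{Principal}).
\end{enumerate}

\subsection{Motivation}

Our method is best understood by comparison with the classical one.

\subsubsection{Visible Lamps}

Let a group $\Lambda$ act on a set $Y$ and consider the lamplighter group $\Gamma=(\Z/2)^{(Y)}\rtimes\Lambda$. The Fourier transform on the lamps gives
\[C^*_r(\Gamma)\cong(\mathbb{C}^2)^{\otimes Y}\rtimes_r\Lambda.\]
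If each non-trivial element of $\Lambda$ moves infinitely many points then $(\mathbb{C}^2)^{\otimes Y}$ is a Cartan subalgebra. The reason is that an element which moves infinitely many lamps changes a generic configuration in infinitely many places. The same reasoning applies when $\mathbb{C}^2$ is replaced by a larger algebra with a Cartan subalgebra, such as $\JS$.

\subsubsection{Hidden Lamps}

A C*-simple group has no such normal subgroup of lamps. However, by a theorem of Robert \cite{Rob12}, the reduced C*-algebra of a free group contains a unital copy of $\JS$. So commuting free subgroups of $\Gamma$ give commuting copies of $\JS$ in $C^*_r(\Gamma)$. Suppose these can be indexed by a $\Gamma$-set $Y$ so that $\Gamma$ approximately permutes them. We can then adjoin genuine lamps, forming
\[C^*_r(\Gamma)\subseteq\JS^{\otimes Y}\rtimes_r\Gamma,\]
and use the approximately inner half-flip of $\JS$ to push the new lamps onto the old copies. If this can be done while barely moving $\Gamma$, the two algebras are isomorphic.

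The difficulty is that a whole orbit of lamps must be pushed at once. For finite orbits a single unitary does this, much as in Szab\'o's equivariant absorption theorem \cite{Sza18}. For $V$ the orbit is infinite, and the copies of $\JS$ attached to different points do not even commute. We replace the missing unitary by an endomorphism, modelled on Cuntz's endomorphisms of $\mathcal{O}_n$ \cite{Cun80}. The main point is to choose the free subgroups so that this endomorphism is surjective.

There is related work on the groups involved. That $V$ is C*-simple is due to Le Boudec and Matte Bon \cite{LBMB18}, and Arimoto \cite{Ari26} showed that $C^*_r(V)$ is selfless. Wreath products over the dyadic points were studied by Brothier \cite{Bro23}. Central sequences for Thompson's group $F$ go back to Jolissaint \cite{Jol98}, and Bruce and Geffen \cite{BG26} proved that $C^*_r(F)$ is $\JS$-stable. Plain $\JS$-stability would not suffice for our purposes, since it is the action on the lamps that removes the isotropy.

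\subsection{Outline}

In \S\ref{Preliminaries} we fix notation and state the results we quote. The two tools used throughout are an intertwining argument, in \S\ref{Intertwinings}, and a supply of almost shift invariant unitaries, in \S\ref{Shifts}. We turn to Thompson's groups in \S\ref{ThompsonGroups}, construct the endomorphisms in \S\ref{Deformations} and show they are automorphisms in \S\ref{Automorphisms}.

To remove all isotropy, we need a model of $\JS$ with an automorphism that moves every orbit. This is built in \S\ref{FreeAutomorphisms} and applied to an iterated wreath product in \S\ref{WreathProducts}.

\section{Effective Groupoids}

\subsection{Preliminaries}\label{Preliminaries}

\begin{ass}
\textbf{Groups are countable and discrete. Groupoids are second countable, Hausdorff and \'etale, with compact unit space.}
\end{ass}

A groupoid $G$ with unit space $G^0$ is \emph{minimal} if every orbit is dense. It is \emph{principal} if its isotropy is $G^0$, and \emph{effective} if the interior of its isotropy is $G^0$. If $G$ is effective then $C(G^0)$ is a Cartan subalgebra of $C^*_r(G)$, with Weyl groupoid $G$, and if $G$ is principal then $C(G^0)$ is a C*-diagonal (see \cite{Ren08} and \cite{Kum86}). If $G$ is minimal and effective then $C^*_r(G)$ is simple (see \cite{Sim20}). If $G$ is principal then the tracial states of $C^*_r(G)$ correspond to the invariant probability measures on $G^0$ (see \cite[II.5.4]{Ren80}).

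For a countable set $Y$, the \emph{restricted power}
\[G^{(Y)}=\{(g_y)\in G^Y:g_y\in G^0\text{ for all but finitely many }y\}\]
is the directed union of the open subgroupoids $G^F\times(G^0)^{Y\setminus F}$, for finite $F\subseteq Y$. It is minimal or principal whenever $G$ is. If a group $\Gamma$ acts on a groupoid $K$ by automorphisms, the semidirect product $K\rtimes\Gamma$ has an arrow $(g,\gamma)$ from $\gamma^{-1}\mathsf{s}(g)$ to $\mathsf{r}(g)$, for each $g\in K$ and $\gamma\in\Gamma$. With minimal tensor products, we have the standard identifications
\[C^*_r(G^{(Y)})=C^*_r(G)^{\otimes Y}\qquad\text{and}\qquad C^*_r(K\rtimes\Gamma)=C^*_r(K)\rtimes_r\Gamma.\]

\begin{prp}\label{Bernoulli}
Let $G$ be minimal and effective, with more than one unit. If $\Gamma$ acts on $Y$ and every $\gamma\neq1$ moves infinitely many points, then $G^{(Y)}\rtimes\Gamma$ is minimal and effective.
\end{prp}

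\begin{proof}
Minimality is inherited from $G^{(Y)}$. Suppose a non-empty basic open set $(U\times(G^0)^{Y\setminus F})\times\{\gamma\}$ consists of isotropy, where $F$ is finite and $U\subseteq G^F$ is open. Its elements $(g,\gamma)$ satisfy $\mathsf{s}(g_{\gamma y})=\mathsf{r}(g_y)$, for all $y$. If $\gamma\neq1$, we can find $y$ such that $y$ and $\gamma y$ are distinct and outside $F$. Choosing different units in these two coordinates gives a contradiction. So $\gamma=1$, and $U$ consists of units because $G^F$ is effective.\qed
\end{proof}

The Jiang-Su algebra $\JS$ is unital, separable, simple and nuclear, with a unique trace and the K-theory of $\mathbb{C}$. It is isomorphic to each of its non-empty countable tensor powers and has approximately inner half-flip (see \cite{JS99}). We call $\beta\in\mathrm{Aut}(\JS)$ \emph{strongly outer} if no non-zero power of $\beta$ is inner on the weak closure of $\JS$ in its tracial representation. The standard example is the shift $\sigma$ on $\JS^{\otimes\Z}\cong\JS$, which takes the $j$th factor to the $(j+1)$th.

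We rely on three known results about $\JS$.

\begin{thm}[{\cite[\S6.3]{Rob12}, see also \cite[Proposition 4.2]{TW14}}]\label{Robert}
If $H$ contains a non-abelian free group then $\JS$ embeds unitally in $C^*_r(H)$.
\end{thm}

\begin{thm}[{\cite[Theorems C and D]{Sza19} and \cite[\S4]{Sza18}, extending \cite{Sat10}}]\label{Szabo}
Let $\alpha\in\mathrm{Aut}(\JS)$ be strongly outer.
\begin{enumerate}
\item There are unitaries $v_k\in\JS\otimes\JS$ with $\|(\alpha\otimes\alpha)(v_k)-v_k\|\rightarrow0$ and $v_k(z\otimes1)v_k^*\rightarrow1\otimes z$, for all $z\in\JS$.
\item For every $\alpha'\in\mathrm{Aut}(\JS)$, there is an isomorphism $\psi:\JS\otimes\JS\rightarrow\JS$ and a unitary $t\in\JS$ with $\psi\circ(\alpha\otimes\alpha')=\Ad(t)\circ\alpha\circ\psi$.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{DPS18}]\label{DPS}
There is an infinite compact metric space $X$ with the K-theory of a point, a minimal uniquely ergodic homeomorphism $\zeta$ of $X$ and a point $x_0\in X$ with the following property. The open subgroupoid
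\[R=\{(m,x)\in\Z\ltimes X:\zeta^i(x)\neq x_0\text{ whenever }\min(0,m)\leq i<\max(0,m)\}\]
is minimal and principal, and $C^*_r(R)\cong\JS$.
\end{thm}

\subsection{Intertwinings}\label{Intertwinings}

The following is Elliott's one-sided intertwining (see \cite[Proposition 2.3.5]{Ror02}). We include the proof because we will need it for automorphisms that are not assumed to be inner.

\begin{prp}\label{Intertwine}
Let $A\subseteq B$ be separable C*-algebras. Then $A\cong B$, as long as there are $\lambda_k\in\mathrm{Aut}(B)$ such that, for all $a\in A$ and $b\in B$,
\[\lambda_k(a)\rightarrow a\qquad\text{and}\qquad\dist(\lambda_k(b),A)\rightarrow0.\]
\end{prp}

\begin{proof}
Take dense sequences $(a_i)$ in $A$ and $(b_i)$ in $B$. Recursively choose a subsequence $(\mu_k)$ of $(\lambda_k)$ and elements $a_{i,k}\in A$, for $i\leq k$, such that
\begin{align*}
\|\mu_k\cdots\mu_1(b_i)-a_{i,k}\|&<2^{-k}\quad\text{for }i\leq k,\\
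\|\mu_k(a)-a\|&<2^{-k}\quad\text{for }a\in\{a_i:i\leq k\}\cup\{a_{i,j}:i\leq j<k\}.
\end{align*}
Let $\Psi_k=\mu_1^{-1}\cdots\mu_k^{-1}|_A$, so $\|\Psi_k(a)-\Psi_{k-1}(a)\|=\|\mu_k(a)-a\|$. Then $(\Psi_k)$ converges pointwise to an isometric *-homomorphism $\Psi:A\rightarrow B$. For $i\leq k$,
\[\|\Psi(a_{i,k})-b_i\|\leq\|\Psi_k(a_{i,k})-b_i\|+\sum_{j>k}2^{-j}<2^{1-k}.\]
Thus $\Psi$ has dense range and so is onto.\qed
\end{proof}

Each of the two limit conditions defines a C*-subalgebra, so it is enough to check them on generators. To construct the $\lambda_k$ on a reduced crossed product, we will use the following observation.

\begin{prp}\label{TraceExtension}
Let $\tau$ be a faithful tracial state on $B$ and let $B_0\subseteq B$ be a dense *-subalgebra. Any *-homomorphism $\lambda:B_0\rightarrow B$ with $\tau\circ\lambda=\tau$ extends to an isometric endomorphism of $B$.
\end{prp}

\begin{proof}
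As $\tau$ is faithful, $\|b\|^2=\lim_k\tau((b^*b)^k)^{1/k}$, for all $b\in B$.\qed
\end{proof}

\subsection{Shifts}\label{Shifts}

We want to move one copy of $\JS$ into a long row of others, in a way that is almost unaffected by sliding the row along. Below, $[2,m]$ is an interval of integers and $\JS^{\otimes[2,m]}\subseteq\JS^{\otimes\Z}$.

\begin{prp}\label{ShiftUnitary}
Let $\beta\in\mathrm{Aut}(\JS)$ be strongly outer or the identity. For any finite $F\subseteq\JS$ and $\epsilon>0$, there is $m\geq2$ and a unitary $w\in\JS\otimes\JS^{\otimes[2,m]}$ such that, for all $z\in F$,
\[\|(\beta\otimes\sigma)(w)-w\|<\epsilon\qquad\text{and}\qquad\dist(w(z\otimes1)w^*,1\otimes\JS^{\otimes[2,m]})<\epsilon.\]
\end{prp}

\begin{proof}
By Theorem \ref{Szabo}(1), or the ordinary half-flip when $\beta=\id$, we have a unitary $v\in\JS\otimes\JS$ with
\[\|(\beta\otimes\beta)(v)-v\|<\epsilon\qquad\text{and}\qquad\|v(z\otimes1)v^*-1\otimes z\|<\epsilon,\text{ for }z\in F.\]
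Theorem \ref{Szabo}(2) gives an isomorphism $\psi:\JS^{\otimes\Z}\otimes\JS^{\otimes\N}\rightarrow\JS^{\otimes\Z}$ and a unitary $t$ with $\psi\circ(\sigma\otimes\beta^{\otimes\N})=\Ad(t)\circ\sigma\circ\psi$. Let $\theta_k:\JS\rightarrow\JS^{\otimes\Z}$ be the restriction of $\psi$ to the $k$th factor of $\JS^{\otimes\N}$. These maps are asymptotically central so, for all $z\in\JS$,
\[\|\sigma(\theta_k(z))-\theta_k(\beta(z))\|=\|t^*\theta_k(\beta(z))t-\theta_k(\beta(z))\|\rightarrow0.\]
Hence $(\beta\otimes\sigma)\circ(\id\otimes\theta_k)-(\id\otimes\theta_k)\circ(\beta\otimes\beta)\rightarrow0$ pointwise. For large $k$, the unitary $(\id\otimes\theta_k)(v)$ therefore satisfies both of the required inequalities, with $\Z$ in place of $[2,m]$.

As the inequalities are strict, a nearby unitary in $\JS\otimes\JS^{\otimes[-r,r]}$ satisfies them with $[-r,r]$ in place of $[2,m]$, for some large $r$. Now apply $\id\otimes\sigma^{r+2}$, which commutes with $\beta\otimes\sigma$ and fixes $\JS\otimes1$.\qed
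\end{proof}

\subsection{Thompson's Groups}\label{ThompsonGroups}

Fix $n\geq2$ and consider finite words $u,v$ and infinite sequences $\xi$ in the alphabet $\{0,\ldots,n-1\}$. The sequences starting with $u$ form the cylinder $[u]$. Two words are \emph{incomparable} if their cylinders are disjoint.

A \emph{partition} is a finite set $P$ of words whose cylinders partition the space of sequences. To \emph{expand} $P$ at $u\in P$ is to replace $u$ by $u0,\ldots,u(n-1)$. Every refinement of $P$ is obtained by finitely many expansions.

The Higman-Thompson group $V=V_n$ consists of the homeomorphisms $g$ that have an \emph{adapted} partition $P$. This means that, for each $u\in P$, there is a word $g(u)$ with $g(u\xi)=g(u)\xi$, for all $\xi$. The words $g(u)$ then form a partition $g(P)$. Thompson's original group is $V_2$ (see \cite{Hig74}).

Let $o=000\cdots$ and let $D$ be the set of all sequences $uo$. This is a dense $V$-invariant set, so each $g\neq1$ moves infinitely many of its points.

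\begin{ass}
\textbf{For the rest of this section, $A=C^*_r(V)$ and $B=\JS^{\otimes D}\rtimes_rV$.}
\end{ass}

We regard $V$ and $A$ as subsets of $B$. The copy of $z\in\JS$ at $d\in D$ is written $z_d$, so $gz_dg^*=z_{gd}$. Let $B_0$ be the dense *-subalgebra spanned by the products $bg$, where $g\in V$ and $b\in\JS^{\otimes F}$, for some finite $F\subseteq D$. Let $\tau$ be the canonical faithful trace on $B$. It extends the unique trace of $\JS^{\otimes D}$ and vanishes on $bg$ when $g\neq1$.

Each word $u$ defines a smaller copy of $B$ inside itself. For $g\in V$, let $\iota_u(g)$ send $u\xi$ to $ug(\xi)$ and fix everything outside $[u]$. Also let $\iota_u(z_d)=z_{ud}$. By Proposition \ref{TraceExtension}, this determines an isometric endomorphism $\iota_u$ of $B$. Checking on generators shows that, for all $b,b'\in B$,
\begin{align}
\tag{Composition}\iota_u(\iota_v(b))&=\iota_{uv}(b).\\
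\tag{Commutation}\label{Commutation}\iota_u(b)\iota_v(b')&=\iota_v(b')\iota_u(b),&&\text{if $u$ and $v$ are incomparable}.\\
\tag{Transport}\label{Transport}g\iota_u(b)g^*&=\iota_v(b),&&\text{if }g(u\xi)=v\xi\text{ for all }\xi.
\end{align}

Our copies of $\JS$ in $A$ will come from a subgroup that avoids runs of zeros.

\begin{dfn}
A word is \emph{good} if it ends in $1$ and does not contain $00$. For incomparable words $v$ and $v'$, let $(v\ v')\in V$ exchange $v\xi$ with $v'\xi$, for all $\xi$, and fix all other sequences. Let $H\leq V$ be generated by the transpositions $(v\ v')$ with $v$ and $v'$ good.
\end{dfn}

\begin{prp}\label{FreeSubgroup}
The group $H$ contains a non-abelian free group.
\end{prp}

\begin{proof}
The words $v_1=11$, $v_2=101$ and $v_3=01$ are good and pairwise incomparable. For $\{i,j,k\}=\{1,2,3\}$ with $j<k$, let
\[s_i=(v_j\ \,v_i1)(v_k\ \,v_i01)\in H.\]
These four words are again good and pairwise incomparable. So $s_i$ is an involution taking $[v_j]\cup[v_k]$ into $[v_i]$. By ping-pong, $s_1,s_2,s_3$ generate $\Z/2*\Z/2*\Z/2$.\qed
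\end{proof}

\subsection{Deformations}\label{Deformations}

Take any unitary $w\in B$. We would like to conjugate by a copy of $w$ at every point of $D$ simultaneously. The corresponding infinite product has no meaning, but its effect on generators can be expressed in terms of the unitary
\[c=w\iota_0(w)^*.\]

For a partition $P$, let $c_P$ be the product of the unitaries $\iota_v(c)$, where $v$ ranges over the proper prefixes of words in $P$, including the empty prefix. The factors are ordered so that each word appears to the left of its extensions. By \eqref{Commutation}, all such orderings give the same product. If $u\in P$ and $Q$ is another partition, it follows that
\begin{equation}\label{Grafting}
c_{(P\setminus\{u\})\cup uQ}=c_P\,\iota_u(c_Q).
\end{equation}
In particular, expanding $P$ at $u$ multiplies $c_P$ on the right by $\iota_u(c)$.

Likewise, let $c_u$ be the ordered product of the $\iota_v(c)$ over the proper prefixes $v$ of a single word $u$, and let
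\[\kappa_u=\Ad(c_u)\circ\iota_u.\]
As $c_{uv}=c_u\iota_u(c_v)$, we have $\kappa_u\circ\kappa_v=\kappa_{uv}$. If $u\in P$ then $c_P$ is $c_u$ followed by factors whose words are incomparable with $u$. So
\begin{equation}\label{KappaP}
\kappa_u=\Ad(c_P)\circ\iota_u,\qquad\text{whenever }u\in P.
\end{equation}

\begin{prp}\label{Deformation}
There is a *-homomorphism $\lambda=\lambda_w:B_0\rightarrow B$ with
\[\lambda(g)=c_{g(P)}\,g\,c_P^*\qquad\text{and}\qquad\lambda(z_{uo})=\kappa_u(wz_ow^*),\]
for all $g\in V$, partitions $P$ adapted to $g$, words $u$ and $z\in\JS$. Moreover,
\begin{equation}\label{LambdaIota}
\lambda\circ\iota_u=\kappa_u\circ\lambda.
\end{equation}
\end{prp}

\begin{proof}
Expanding $P$ at $u$ expands $g(P)$ at $g(u)$, and $\iota_{g(u)}(c)g\iota_u(c)^*=g$ by \eqref{Transport}. So $\lambda(g)$ does not depend on $P$. Given $g,h\in V$, choose $P$ adapted to $h$ with $h(P)$ adapted to $g$. We then see that $\lambda(g)\lambda(h)=\lambda(gh)$. By \eqref{KappaP} and \eqref{Transport}, for all $b\in B$,
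\begin{equation}\label{Covariance}
\lambda(g)\kappa_u(b)\lambda(g)^*=\kappa_{g(u)}(b),\qquad\text{whenever $u$ lies in a partition adapted to }g.
\end{equation}

Next, as $\iota_0(z_o)=z_o$,
\[\kappa_0(wz_ow^*)=c\,\iota_0(w)z_o\iota_0(w)^*c^*=wz_ow^*.\]
So appending zeros to $u$ does not change $\kappa_u(wz_ow^*)$, and $\lambda(z_{uo})$ is well defined. Distinct points of $D$ can be written as $uo$ and $vo$ with $u$ and $v$ incomparable. The ranges of $\kappa_u$ and $\kappa_v$ then commute, by \eqref{KappaP} applied to a partition containing both words. As $\JS$ is nuclear, we get a unital *-homomorphism on $\JS^{\otimes D}$. Writing $d=uo$ with $u$ sufficiently long, \eqref{Covariance} gives $\lambda(g)\lambda(z_d)\lambda(g)^*=\lambda(z_{gd})$. Thus $\lambda$ is defined on $B_0$.

On the elements $z_{vo}$, equation \eqref{LambdaIota} follows from $\kappa_{uv}=\kappa_u\circ\kappa_v$. For $g\in V$, take a partition $P$ containing $u$ and a partition $Q$ adapted to $g$. Then $(P\setminus\{u\})\cup uQ$ is adapted to $\iota_u(g)$, so \eqref{Grafting} yields
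\[\lambda(\iota_u(g))=c_P\,\iota_u(c_{g(Q)}gc_Q^*)\,c_P^*=\kappa_u(\lambda(g)).\qed\]
\end{proof}

\subsection{Automorphisms}\label{Automorphisms}

So far we know neither that $\lambda$ is bounded nor that its range is large. Both will follow once $w$ is suitably placed. Let $E\subseteq B$ be the C*-subalgebra generated by
\[\{z_o:z\in\JS\}\ \cup\ \bigcup_{j\geq2}\iota_{0^j1}[H].\]

\begin{ass}\label{wInE}
\textbf{The unitary $w$ lies in $E$.}
\end{ass}

Note that $\iota_0[E]\subseteq E\subseteq\iota_{00}[B]$, and hence $c\in\iota_{00}[B]$.

\begin{prp}\label{FixesH}
For all $h\in H$, we have $\lambda(h)=h$.
\end{prp}

\begin{proof}
It suffices to take $h=(v\ v')$ with $v$ and $v'$ good. Let $P$ be the coarsest partition containing $v$ and $v'$. It is adapted to $h$ and $h(P)=P$, so $\lambda(h)=c_Phc_P^*$. The factors of $c_P$ are the elements $\iota_u(c)\in\iota_{u00}[B]$, where $u$ is a proper prefix of $v$ or $v'$.

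We claim that each such $u00$ is incomparable with $v$. If $u$ is a proper prefix of $v$, this holds because $v$ ends in $1$ and does not contain $00$. Otherwise $u$ is a proper prefix of $v'$ only, and then $u$ itself is incomparable with $v$. By symmetry, $u00$ is also incomparable with $v'$. Thus $h$ fixes $[u00]$ pointwise and so commutes with $\iota_u(c)$, by \eqref{Transport}. Therefore $h$ commutes with $c_P$.\qed
\end{proof}

\begin{prp}\label{Isometric}
The map $\lambda$ extends to an isometric endomorphism of $B$.
\end{prp}

\begin{proof}
We show that $\tau\circ\lambda=\tau$ and apply Proposition \ref{TraceExtension}. On $\JS^{\otimes D}$ this follows from uniqueness of the trace. It remains to show that $\tau(\lambda(bg))=0$ when $g\neq1$ and $b\in\JS^{\otimes F}$, for some finite $F\subseteq D$.

As $g$ moves a non-empty open set, there are incomparable words $u$ and $v$ with $[u]\cap F=\emptyset$ and $g(u\xi)=v\xi$, for all $\xi$. For $h\in H$, let $g_h=\iota_u(h)\iota_v(h)^{-1}\in V$. As $\iota_u(h)$ commutes with $b$, \eqref{Transport} gives
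\[\iota_u(h)\,bg\,\iota_u(h)^*=b\,g_h\,g.\]
Fix a partition $P$ containing $u$ and $v$. By \eqref{KappaP}, \eqref{LambdaIota} and Proposition \ref{FixesH}, $\lambda(g_h)=c_Pg_hc_P^*$. As $\tau$ is a trace, it follows that
\[\tau(\lambda(bg))=\tau(\lambda(b)\lambda(g_h)\lambda(g))=\tau(yg_h),\qquad\text{where}\quad y=c_P^*\lambda(g)\lambda(b)c_P.\]
The group elements $g_h$ are distinct and hence orthonormal in $L^2(B,\tau)$. By Bessel's inequality, $\sum_{h\in H}|\tau(yg_h)|^2<\infty$. As $H$ is infinite and all the terms are equal, they must vanish.\qed
\end{proof}

By continuity, \eqref{LambdaIota} now holds on all of $B$.

\begin{prp}\label{Onto}
The map $\lambda$ is an automorphism of $B$.
\end{prp}

\begin{proof}
We first claim that $\lambda$ agrees with $\Ad(w)$ on $E$. For the elements $z_o$ this is the definition. For $u=0^j1$, the product $c_u$ telescopes:
\[c_u=c\,\iota_0(c)\cdots\iota_{0^j}(c)=w\,\iota_{0^{j+1}}(w)^*.\]
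The last factor commutes with $\iota_u[B]$. So for $h\in H$, Proposition \ref{FixesH} gives $\lambda(\iota_u(h))=\kappa_u(h)=w\iota_u(h)w^*$. This proves the claim and, in particular,
\[\lambda(w)=w.\]

We now show by induction on the length of $u$ that $\iota_u(w)\in\lambda[B]$. The empty word has just been dealt with. If $u=vi$, for a letter $i$, then $c_u=c_v\iota_v(w)\iota_{v0}(w)^*$. The last factor commutes with $\iota_u(w)$, either because $u=v0$ or by \eqref{Commutation}. Thus
\[\lambda(\iota_u(w))=\kappa_u(w)=y\,\iota_u(w)\,y^*,\qquad\text{where}\quad y=c_v\iota_v(w).\]
Here $y$ is a product of elements $\iota_{v'}(w)$ and their adjoints, with each $v'$ no longer than $v$. So $y\in\lambda[B]$ by induction, and hence $\iota_u(w)\in\lambda[B]$.

It follows that $\lambda[B]$ contains every $c_P$ and $c_u$. The formulas in Proposition \ref{Deformation} then show that it contains every $g\in V$ and every $z_d$.\qed
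\end{proof}

\begin{thm}\label{Thompson}
For every $n\geq2$,
\[C^*_r(V_n)\ \cong\ \JS^{\otimes D}\rtimes_rV_n\ \cong\ C^*_r(R^{(D)}\rtimes V_n).\]
In particular, $C^*_r(V_n)$ has a Cartan subalgebra, whose Weyl groupoid is the minimal effective groupoid $R^{(D)}\rtimes V_n$ with the trivial twist.
\end{thm}

\begin{proof}
By Theorem \ref{Robert} and Proposition \ref{FreeSubgroup}, there is a unital embedding $\rho:\JS\rightarrow C^*_r(H)\subseteq A$. The maps $z\mapsto z_o$ and $\iota_{0^j1}\circ\rho$, for $j\geq2$, have pairwise commuting ranges. They therefore define a unital *-homomorphism
\[\phi:\JS\otimes\JS^{\otimes[2,\infty)}\rightarrow E\]
such that
\[\phi(z\otimes1)=z_o,\qquad\phi[1\otimes\JS^{\otimes[2,\infty)}]\subseteq A\qquad\text{and}\qquad\iota_0\circ\phi=\phi\circ(\id\otimes\sigma).\]
Apply Proposition \ref{ShiftUnitary} with $\beta=\id$, with $\epsilon\rightarrow0$ and with $F$ running through the initial segments of a dense sequence. Composing with $\phi$, we obtain unitaries $w_k\in E$ such that, for all $z\in\JS$,
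\[w_k\iota_0(w_k)^*\rightarrow1\qquad\text{and}\qquad\dist(w_kz_ow_k^*,A)\rightarrow0.\]

By Proposition \ref{Onto}, each $\lambda_k=\lambda_{w_k}$ is an automorphism of $B$. For fixed $P$ and $u$, the corresponding unitaries $c_P$ and $c_u$ converge to $1$, since they have a fixed number of factors. So $\lambda_k(g)\rightarrow g$, for all $g\in V$, and
\[\|\lambda_k(z_{uo})-\iota_u(w_kz_ow_k^*)\|\rightarrow0.\]
As $\iota_u[A]\subseteq A$, this gives $\dist(\lambda_k(z_d),A)\rightarrow0$, for all $d\in D$. Thus $A\cong B$, by Proposition \ref{Intertwine}. The remaining statements follow from Theorem \ref{DPS} and Proposition \ref{Bernoulli}.\qed
\end{proof}

\begin{cor}\label{Retracts}
Every countable group $\Lambda$ is a retract of a C*-simple group $\Gamma$ such that $C^*_r(\Gamma)$ has a Cartan subalgebra. If $\Lambda$ is finitely generated then $\Gamma$ can be chosen finitely generated too.
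\end{cor}

\begin{proof}
Let $\Lambda'=\Lambda\times\Z$ and $\Gamma=V\wr\Lambda'$. With $G=R^{(D)}\rtimes V$, Theorem \ref{Thompson} gives
\[C^*_r(\Gamma)=C^*_r(V)^{\otimes\Lambda'}\rtimes_r\Lambda'\cong C^*_r(G^{(\Lambda')}\rtimes\Lambda').\]
This groupoid is minimal and effective, by Proposition \ref{Bernoulli}. The last statement holds because $V$ is finitely generated.\qed
\end{proof}

\section{Principal Groupoids}

The groupoid in Theorem \ref{Thompson} still has some isotropy, e.g.\ every constant configuration is fixed by all of $V$. To avoid this, the stabiliser of a lamp should act on that lamp, and should do so without preserving any orbit.

\subsection{Free Automorphisms}\label{FreeAutomorphisms}

Let $X$, $\zeta$, $x_0$ and $R$ be as in Theorem \ref{DPS}, and let $\nu$ be the $\zeta$-invariant probability measure. As $X$ is infinite and $\zeta$ is minimal, there are no periodic points and every forward or backward half-orbit is dense. Each orbit passes through $x_0$ at most once. So for every $x\in X$,
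\begin{equation}\label{HalfLine}
(m,x)\in R\ \text{ for all }m\geq0\qquad\text{or}\qquad(m,x)\in R\ \text{ for all }m\leq0.
\end{equation}

Let $\Omega=\prod_{k\geq0}X$. The group $M=\bigoplus_{k\geq1}\Z$ acts freely on $\Omega$, with the $k$th generator $e_k$ applying $\zeta$ to both the $0$th and $k$th coordinates. Let
\[K=\{(m,\omega)\in M\ltimes\Omega:(m_k,\omega_k)\in R\text{ for all }k\geq1\}.\]
This is an open subgroupoid containing all the units, so it is principal and amenable.

\begin{prp}\label{KMinimal}
The groupoid $K$ is minimal and has a unique invariant probability measure.
\end{prp}

\begin{proof}
Take $\omega\in\Omega$ and non-empty open sets $U_0,\ldots,U_k\subseteq X$. By \eqref{HalfLine}, for $1\leq i\leq k$ we can choose $(m_i,\omega_i)\in R$ with $\zeta^{m_i}(\omega_i)\in U_i$. We can then choose $(m_{k+1},\omega_{k+1})\in R$ with $\zeta^{m_1+\cdots+m_{k+1}}(\omega_0)\in U_0$. Thus every orbit is dense.

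The product of copies of $\nu$ is invariant. Conversely, let $\mu$ be any invariant probability measure. For $k\geq1$, the set $\{\omega:\omega_k=x_0\}$ is null, because its translates by $-je_k$, for $j\geq0$, are disjoint and implemented by bisections of $K$. Outside this set, $e_k$ is implemented by a bisection of $K$. So $\mu$ is $M$-invariant.

On functions of the coordinates $0,\ldots,k$, the generator $e_{k+1}$ acts by $\zeta$ in the $0$th coordinate alone. So $\mu$ is invariant under $\zeta$ in the $0$th coordinate, and hence in each coordinate separately. In $\mu(f_0\otimes\cdots\otimes f_k)$ we may therefore replace each $f_i\in C(X)$ by its ergodic averages. These converge uniformly to $\nu(f_i)$, so $\mu$ is the product measure.\qed
\end{proof}

\begin{prp}\label{KTheory}
The unital map $\mathbb{C}\rightarrow C^*_r(K)$ is an isomorphism on K-theory.
\end{prp}

\begin{proof}
Define $K_{(k)}$ in the same way as $K$, using only the coordinates $0,\ldots,k$ and the generators $e_1,\ldots,e_k$. Then $C^*_r(K)$ is the inductive limit of the algebras $A_k=C^*_r(K_{(k)})$, starting with $A_0=C(X)$. As $X$ has the K-theory of a point, $C_0(X\setminus\{x_0\})$ has zero K-theory. By the K\"unneth formula, so does
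\[J_k=A_k\otimes C_0(X\setminus\{x_0\}).\]
In particular, $A_k\rightarrow A_k\otimes C(X)$ is an isomorphism on K-theory.

By the definition of $R$, the algebra $A_{k+1}$ is the crossed product of $A_k\otimes C(X)$ by the partial automorphism with domain $J_k$ induced by $e_{k+1}$. Exel's exact sequence \cite{Exe94} for such a crossed product relates the K-theory of the domain, the coefficient algebra and the crossed product. As the first of these vanishes, the inclusion $A_k\otimes C(X)\rightarrow A_{k+1}$ is also an isomorphism on K-theory. The result follows by continuity of K-theory.\qed
\end{proof}

\begin{prp}\label{FreeModel}
There is a minimal principal groupoid $G$ with $C^*_r(G)\cong\JS$ and an automorphism $\beta$ of $G$ such that, for all $\omega\in G^0$ and $j\neq0$,
\begin{equation}\label{Free}\tag{Orbit Free}
\beta^j(\omega)\text{ is not in the orbit of }\omega.
\end{equation}
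The induced automorphism of $\JS$ is strongly outer.
\end{prp}

\begin{proof}
Let $G=K\times R$, which is minimal, principal and amenable. The algebra $C^*_r(G)=C^*_r(K)\otimes\JS$ is unital, separable, simple, nuclear and $\JS$-stable, and it satisfies the UCT by \cite{Tu99}. Such algebras are classified by K-theory and traces (see \cite[Theorem A]{CGSTW23}). By Propositions \ref{KMinimal} and \ref{KTheory}, it has a unique trace, its $K_0$-group is $\Z[1]$ and its $K_1$-group is $0$. Hence it is isomorphic to $\JS$.

Let $\beta$ apply $\zeta$ to the $0$th coordinate of $\Omega$ and fix everything else. This commutes with $M$ and preserves $K$, so it is an automorphism of $G$. If $\beta^j(\omega)=m\omega$, for some $\omega\in\Omega$ and $m\in M$, then the coordinates $k\geq1$ force $m=0$ and hence $j=0$. This proves \eqref{Free}.

Finally, suppose $a$ lies in the weak closure and $af=\beta^j(f)a$, for all $f\in C(G^0)$, where $j\neq0$. Viewed as a square integrable function on $G$, the element $a$ is then essentially supported on the arrows $g$ with $\mathsf{r}(g)=\beta^j(\mathsf{s}(g))$. By \eqref{Free} there are no such arrows, so $a=0$. Thus no unitary implements $\beta^j$.\qed
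\end{proof}

\begin{ass}
\textbf{We fix $G$ and $\beta$ as in Proposition \ref{FreeModel} and identify $C^*_r(G)$ with $\JS$.}
\end{ass}

\subsection{Wreath Products}\label{WreathProducts}

Let a group $\Gamma$ act on a countable set $Y$. A \emph{cocycle} is a map $\ell:\Gamma\times Y\rightarrow\Z$ with $\ell(\gamma\delta,y)=\ell(\gamma,\delta y)+\ell(\delta,y)$. It determines corresponding actions on $G^{(Y)}$ and $\JS^{\otimes Y}$, given by
\begin{equation}\label{TwistedAction}
(\gamma g)_{\gamma y}=\beta^{\ell(\gamma,y)}(g_y)\qquad\text{and}\qquad\gamma\cdot z_y=(\beta^{\ell(\gamma,y)}(z))_{\gamma y}.
\end{equation}

\begin{dfn}
We say $(Y,\ell)$ \emph{detects} $\gamma\in\Gamma$ if $\gamma^jy=y$ and $\ell(\gamma^j,y)\neq0$, for some $j\geq1$ and $y\in Y$.
\end{dfn}

\begin{prp}\label{DetectPrincipal}
If $(Y,\ell)$ detects every $\gamma\neq1$ then $G^{(Y)}\rtimes\Gamma$ is minimal and principal.
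\end{prp}

\begin{proof}
As $G^{(Y)}$ is minimal and principal, it suffices to show that no $\gamma\neq1$ takes a unit $\omega$ into its own $G^{(Y)}$-orbit. If it did, so would all its powers, since $\gamma$ acts by an automorphism. Take $j$ and $y$ as in the definition. Then $(\gamma^j\omega)_y=\beta^{\ell(\gamma^j,y)}(\omega_y)$ would lie in the $G$-orbit of $\omega_y$, contradicting \eqref{Free}.\qed
\end{proof}

Let $\mathcal{P}$ be the class of torsion-free groups with a finite index subgroup that is a finite direct product of finitely generated free groups. These groups are finitely generated and residually finite. If $\Gamma\in\mathcal{P}$ acts on a finite set $I$ then $\F_2^I\rtimes\Gamma\in\mathcal{P}$. Indeed, this is an extension of torsion-free groups, and a finite index subgroup of $\Gamma$ of the required form can be chosen to act trivially on $I$.

\begin{prp}\label{Detect}
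If $\Gamma\in\mathcal{P}$ then each $\gamma\neq1$ is detected by some $(Y,\ell)$ with $Y$ finite.
\end{prp}

\begin{proof}
Some power $\gamma^j\neq1$ lies in the product of free groups, and so has a non-trivial coordinate $f$. By Hall's theorem \cite{Hal49}, $f$ is part of a basis of a finite index subgroup of the corresponding free factor. Hence there is a finite index subgroup $\Lambda\leq\Gamma$ containing $\gamma^j$ and a homomorphism $\chi:\Lambda\rightarrow\Z$ with $\chi(\gamma^j)=1$. Let $Y=\Gamma/\Lambda$ and choose a section $s:Y\rightarrow\Gamma$ with $s(\Lambda)=1$. Then $\ell(\delta,y)=\chi(s(\delta y)^{-1}\delta s(y))$ is a cocycle, $\gamma^j$ fixes the coset $\Lambda$ and $\ell(\gamma^j,\Lambda)=1$.\qed
\end{proof}

The group we want is obtained by alternating two steps. We add lamps to detect the elements constructed so far, and then add free subgroups to absorb those lamps.

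\begin{thm}\label{Principal}
There is a non-trivial countable torsion-free residually finite group $\Gamma$ and a minimal principal groupoid $G'$ with
\[C^*_r(\Gamma)\cong C^*_r(G').\]
In particular, $\Gamma$ is C*-simple and $C^*_r(\Gamma)$ has a C*-diagonal.
\end{thm}

\begin{proof}
Fix finite sets $F_1\subseteq F_2\subseteq\cdots$ with dense union in $\JS$. Start with $\Gamma_1=\F_2$ and $Y_0=\emptyset$. Suppose we have groups $\Gamma_1\leq\cdots\leq\Gamma_k$ in $\mathcal{P}$, each with a chosen finite generating set, together with a finite $\Gamma_k$-set $Y_{k-1}$ and a cocycle $\ell$ on it. Let $S_k\subseteq\Gamma_k$ consist of the products of at most $k$ of these generators and their inverses.

Using Proposition \ref{Detect} and disjoint unions, enlarge $Y_{k-1}$ to a finite $\Gamma_k$-set $Y_k$, extending $\ell$ so that it detects every element of $S_k\setminus\{1\}$. Choose $0<\epsilon_k<1/k$ with
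\begin{equation}\label{Epsilon}
\epsilon_k\sum_{y\in Y_k}|\ell(\gamma,y)|<1/k,\qquad\text{for all }\gamma\in S_k.
\end{equation}
Apply Proposition \ref{ShiftUnitary} to $\beta$, $F_k$ and $\epsilon_k$ to get a unitary $w_k\in\JS\otimes\JS^{\otimes[2,m]}$, and let $m_k=m+2$. The interval $[2,m+1]$ injects into $\Z/m_k$. So we may regard $w_k$ as an element of $\JS\otimes\JS^{\otimes\Z/m_k}$, and the inequalities of Proposition \ref{ShiftUnitary} remain valid with $\sigma$ denoting the cyclic shift.

Now $\Gamma_k$ acts on $I_k=Y_k\times\Z/m_k$ by $\gamma(y,i)=(\gamma y,i+\ell(\gamma,y))$. Let
\[\Gamma_{k+1}=\F_2^{I_k}\rtimes\Gamma_k\in\mathcal{P}.\]
Extend the action and cocycle on $Y_k$ to $\Gamma_{k+1}$ via the retraction $\Gamma_{k+1}\rightarrow\Gamma_k$. This completes the recursion.

Let $\Gamma=\bigcup_k\Gamma_k$ and $Y=\bigcup_kY_k$. Then $\Gamma$ is torsion-free, and it is residually finite because it retracts onto each $\Gamma_k$. The sets $S_k$ increase to $\Gamma$, so $(Y,\ell)$ detects every $\gamma\neq1$. By Proposition \ref{DetectPrincipal}, $G'=G^{(Y)}\rtimes\Gamma$ is minimal and principal. It remains to show that $A=C^*_r(\Gamma)$ is isomorphic to
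\[B=C^*_r(G')=\JS^{\otimes Y}\rtimes_r\Gamma.\]

Fix a unital copy of $\JS$ in $C^*_r(\F_2)$, using Theorem \ref{Robert}. For each $k$, the subgroup $\F_2^{I_k}$ then provides commuting copies of $\JS$ in $A$, indexed by $I_k$. This subgroup fixes $Y_k$ pointwise, with zero cocycle, so these copies also commute with $\JS^{\otimes Y_k}$. For $y\in Y_k$, define
\[\phi_{k,y}:\JS\otimes\JS^{\otimes\Z/m_k}\rightarrow B\]
by sending $z\otimes1$ to $z_y$ and the $i$th of the remaining factors to the copy indexed by $(y,i)$. For fixed $k$, these maps have commuting ranges. By \eqref{TwistedAction} and the definition of the action on $I_k$, for all $\gamma\in\Gamma_k$,
\[\Ad(\gamma)\circ\phi_{k,y}=\phi_{k,\gamma y}\circ(\beta\otimes\sigma)^{\ell(\gamma,y)}.\]

Let $W_k=\prod_{y\in Y_k}\phi_{k,y}(w_k)$. For $\gamma\in S_k$, the inequality \eqref{Epsilon} gives
\[\|\gamma W_k\gamma^*-W_k\|\leq\sum_{y\in Y_k}\|(\beta\otimes\sigma)^{\ell(\gamma,y)}(w_k)-w_k\|\leq\epsilon_k\sum_{y\in Y_k}|\ell(\gamma,y)|<1/k.\]
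Also, for $y\in Y_k$ and $z\in F_k$, the element
\[W_kz_yW_k^*=\phi_{k,y}(w_k(z\otimes1)w_k^*)\]
is within $1/k$ of $\phi_{k,y}[1\otimes\JS^{\otimes\Z/m_k}]\subseteq A$. So the automorphisms $\Ad(W_k)$ satisfy the hypotheses of Proposition \ref{Intertwine}, and hence $A\cong B$.\qed
\end{proof}

\begin{rmk}
The group in Theorem \ref{Principal} is not finitely generated. We do not know if it can be replaced by a finitely generated C*-simple group, nor if $C^*_r(V)$ has a C*-diagonal. Our method for removing isotropy cannot handle torsion, as an element of finite order is never detected.
\end{rmk}

\end{document}
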